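\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\title{The Satake compactification of $M_g$ is normal\\ if and only if $g\leq 4$}
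\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the closure of $M_g$ in the Satake compactification of $A_g$ is normal if and only if $g\leq 4$. For $g\geq 5$, we determine all normal points of the closed Jacobian locus in the Siegel upper half-space. In particular, the product of an abelian surface with the Jacobian of a smooth curve $C$ is a normal point exactly when the Wahl map of $C$ is surjective. As a consequence, for $g\geq 5$ and large divisible $k$, the restrictions of Siegel modular forms of weight $k$ have codimension of order $k^{3g-6}$ among the Teichm\"uller modular forms.
\end{abstract}

\section{Introduction}

\subsection{The Jacobian locus and the Satake compactification}

We work over $\C$ and assume $g\geq 2$. Let $\HH_g$ be the Siegel upper half-space, and let $A_g=\Sp(2g,\Z)\backslash \HH_g$ be the coarse moduli space of principally polarized abelian varieties. Its \textit{Satake compactification}
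$$A_g^S=A_g\sqcup A_{g-1}\sqcup\dots\sqcup A_0$$
is the normal projective variety associated to the graded ring of Siegel modular forms. The Torelli map $[C]\mapsto [J(C)]$ embeds the coarse moduli space $M_g$ of smooth curves in $A_g$. The \textit{Satake compactification of $M_g$} is the reduced closure
$$M_g^S\subset A_g^S.$$

We denote by $\J_g\subset \HH_g$ the reduced preimage of $M_g^S\cap A_g$, and call it the \textit{Jacobian locus}. Its points are the period matrices of products $J(C_1)\times\dots\times J(C_r)$, where the $C_i$ are smooth curves whose genera are positive and sum to $g$. Such a point is \textit{decomposable} if $r\geq 2$. Products and factors of abelian varieties are always understood to be principally polarized.

\subsection{The local Torelli problem at the boundary}

The local Torelli problem asks whether every local function on the moduli space of curves is a function of the periods. For smooth curves it was solved by Oort and Steenbrink \cite{OS}, whose theorem shows in particular that $\J_g$ is normal at all indecomposable points. At the boundary, the period map contracts subvarieties of $\overline{M}_g$, so the functions to consider are those defined near an entire fiber. These form the normalization of $M_g^S$. The local Torelli problem thus becomes the question of whether $M_g^S$ is normal.

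For $g\leq 3$ we have $M_g^S=A_g^S$. For $g=4$, Igusa \cite{Igusa} proved that $\J_4$ is the divisor of the Schottky form, which implies normality away from the cusps. In higher genus, Hain \cite[\S 6]{HainLS} studied the Jacobian locus along the hyperelliptic and decomposable loci. Codogni and Shepherd-Barron \cite{CSB} showed that $M_g^S$ meets the boundary of $A_g^S$ non-transversally, and Drakengren \cite{Dra} computed the pullbacks of the ideals of the product loci to the moduli space of compact type curves. To our knowledge, the normality of $M_g^S$ has not been decided for any $g\geq 4$. We decide it in every genus.

\begin{theorem}\label{mainthm}
The Satake compactification $M_g^S$ is normal if and only if $g\leq 4$. For $g\geq 5$, its non-normal locus has codimension $3$, and $M_g^S$ is not Cohen--Macaulay.
\end{theorem}

The proof is completed in Section \ref{final}. Most of the work is a local study of $\J_g$ at its decomposable points.

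\subsection{The normal points of the Jacobian locus}

The answer at a decomposable point involves the following map.

\begin{definition}
The \textit{Wahl map} of a smooth curve $C$ with canonical bundle $K$ is
$$W\colon \textstyle\bigwedge^2H^0(C,K)\to H^0(C,K^3),\qquad W(f\,dx\wedge h\,dx)=(fh'-hf')\,dx^3.$$
\end{definition}

A hyperelliptic involution acts trivially on the source of $W$ and nontrivially on the target. Hence a curve with surjective Wahl map is not hyperelliptic.

\begin{theorem}\label{refinedthm}
Let $g\geq 5$, and let $\tau\in\J_g$ be a period matrix of a decomposable abelian variety $X$. Then $\J_g$ is normal at $\tau$ if and only if $X\cong B\times J(C)$ for a smooth curve $C$, and one of the following holds:
\begin{itemize}
\item[(1)] $\dim B=1$ and $C$ is not hyperelliptic;
\item[(2)] $\dim B=2$ and the Wahl map of $C$ is surjective.
\end{itemize}
In (2), the surface $B$ may be a product of elliptic curves.
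\end{theorem}

Theorem \ref{refinedthm} is proven in Section \ref{localsection}. We expand functions near a fiber of the period map in the parameters smoothing the nodes, and compare their leading terms with those of functions of the periods. For a single node with parameter $s$, the off-diagonal block of the period matrix is divisible by $s$, and its leading term has rank one. Its $2\times 2$ minors are divisible by $s^3$, and their leading terms are products of Wronskians. This is where the Wahl map enters. Expansions of this kind go back to Fay \cite{Fay} and Yamada \cite{Yamada}, and were extended to all stable curves by Hu and Norton \cite{HN}. For curves with three nodes, we use a lemma of Drakengren \cite{Dra}.

The Wahl map is not surjective in genus at most $9$, for dimension reasons. It is not surjective for a hyperplane section of a K3 surface \cite{Wahl}, and a general curve of genus $11$ is such a section \cite{MM}. It is surjective for a general curve of genus $10$ or at least $12$ \cite{CHM}. Arbarello, Bruno and Sernesi \cite[Theorem 1]{ABS} proved that a Brill--Noether--Petri curve of genus at least $12$ has non-surjective Wahl map exactly when it lies on a polarized K3 surface or on a limit of such surfaces. We therefore obtain:

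\begin{corollary}
Let $g\geq 5$, let $B$ be a principally polarized abelian surface, and let $C$ be a smooth curve of genus $g-2$.
\begin{itemize}
\item[(1)] For general $C$, the locus $\J_g$ is normal at $B\times J(C)$ if and only if $g=12$ or $g\geq 14$.
\item[(2)] If $g\geq 14$ and $C$ is a Brill--Noether--Petri curve, then $\J_g$ fails to be normal at $B\times J(C)$ if and only if $C$ lies on a polarized K3 surface or on a limit of such surfaces.
\end{itemize}
\end{corollary}

\subsection{Teichm\"uller modular forms}

Let $\lambda$ be the determinant of the Hodge bundle. For $g\geq 3$, a \textit{Teichm\"uller modular form} of weight $k$ is a section of $\lambda^k$ on the moduli stack $\mathcal{M}_g$ \cite{Ichikawa}. Examples arise as partition functions of vertex operator algebras \cite{CC}. Restricting Siegel modular forms gives a map
$$\mathrm{res}_k\colon M_k(\Sp(2g,\Z))\to H^0(\mathcal{M}_g,\lambda^k).$$
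If $g$ and $k$ are both odd, the source is zero. To exclude such effects of automorphisms, fix an even integer $k_0>0$ for which $\lambda^{k_0}$ defines an ample line bundle on $A_g^S$, and consider only multiples of $k_0$.

\begin{theorem}\label{formsthm}
Let $k$ range over the sufficiently large multiples of $k_0$. For $g=3,4$, the map $\mathrm{res}_k$ is surjective. For $g\geq 5$, the dimension of its cokernel is a polynomial in $k$ of degree exactly $3g-6$.
\end{theorem}

\subsection{Further directions}

The non-normal locus is closed, so our results also give many non-normal points among the cusps. They do not decide all of them.
\begin{itemize}
\item[]\textbf{Question 1:} For $g\geq 5$, at which points of $M_{g-1}$ and $M_{g-2}$ is $M_g^S$ normal?
\end{itemize}
Theorem \ref{refinedthm} also describes the normal points of the coarse space $M_g^S\cap A_g$, apart from one case (see Remark \ref{coarse}).
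\begin{itemize}
\item[]\textbf{Question 2:} Let $B$ be an abelian surface, and let $C$ be a non-hyperelliptic curve with nontrivial automorphisms and non-surjective Wahl map. When is $M_g^S$ normal at $B\times J(C)$?
\end{itemize}

\section{Normality at decomposable points}\label{localsection}

In Section \ref{setup}, we describe the normalization of $\J_g$ by functions near the fibers of the period map. Sections \ref{coords}--\ref{twofactors} treat products of two Jacobians, and Section \ref{threefactors} treats the product of a Jacobian with two elliptic curves. Theorem \ref{refinedthm} is deduced in Section \ref{proofrefined}. Throughout, $g\geq 5$.

\subsection{Functions along a fiber}\label{setup}

Let $\T_g$ be the moduli space of stable curves of compact type with a \textit{marking}, that is, a symplectic basis of the first integral homology group (see \cite{HainFT}). It is a complex manifold of dimension $3g-3$, and the period map
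$$t\colon \T_g\to\HH_g$$
is proper with image $\J_g$. The singular curves form a normal crossings divisor with smooth components. On each component, a node induces a fixed splitting of the homology.

Let $\sigma$ be the involution of $\T_g$ which changes the sign of the marking. By \cite{OS}, the map $\T_g/\sigma\to \J_g$ is an isomorphism over the indecomposable points. Since $\T_g/\sigma$ is normal, the normalization of $\OO_{\J_g}$ is $(t_*\OO_{\T_g})^\sigma$. Fix $\tau\in \J_g$ and write $\OO=\OO_{\HH_g,\tau}$. Then
\begin{equation}\label{criterion}
\J_g\text{ is normal at }\tau\iff t^*\colon\OO\to (t_*\OO_{\T_g})^\sigma_\tau\text{ is surjective.}
\end{equation}

For a connected component $F$ of $t^{-1}(\tau)$, let $R$ be the ring of germs of holomorphic functions on $\T_g$ along $F$. This is a local ring of the Stein factorization of $t$. It is therefore normal of dimension $3g-3$ and finite over $\OO$. The stalk $(t_*\OO_{\T_g})_\tau$ is the product of these rings over all components $F$.

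\begin{lemma}\label{approx}
Let $y\in F$. Assume that for all $r\in R$ and $n\geq 0$, there is an $f\in\OO$ such that $r-t^*f$ vanishes to order at least $n$ at $y$. Then $t^*\OO=R$.
\end{lemma}

\begin{proof}
We first show that $\widehat R\to\widehat\OO_{\T_g,y}$ is injective. Let $x=(x_1,\dots,x_{3g-3})$ be a system of parameters of $R$. Since $t$ is generically finite, the Jacobian determinant of $x$ is a nonzero germ at $y$. By the chain rule, the kernel of $\C[[x]]\to\widehat\OO_{\T_g,y}$ is stable under all partial derivatives, so it is zero. The ring $\widehat R$ is a domain which is finite over $\C[[x]]$. Each of its nonzero ideals therefore meets $\C[[x]]$ nontrivially, and injectivity follows.

The preimages in $\widehat R$ of the ideals $\m_y^n$ thus have zero intersection. By Chevalley's lemma \cite{Chevalley}, they are eventually contained in any given power of the maximal ideal. Hence the elements of $R$ vanishing to sufficiently high order at $y$ lie in $\m_\tau R$. We get $R=t^*\OO+\m_\tau R$, and conclude by Nakayama's lemma.
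\end{proof}

We use two classical facts about a smooth curve $C$ with normalized differentials $\eta_j$. By \textit{Noether's theorem}, the $\eta_j$ generate the canonical ring if $C$ is not hyperelliptic. By \textit{Rauch's formula}, the Kodaira--Spencer isomorphism identifies the differential of the $(j,k)$-th period with $\eta_j\eta_k$, up to a universal nonzero constant. In particular, the period map is an immersion at $C$ if $C$ is non-hyperelliptic or of genus at most $2$.

\subsection{Local coordinates for two factors}\label{coords}

Let $\tau$ be the block diagonal period matrix of $J(C_1)\times J(C_2)$, where $C_1,C_2$ are smooth marked curves of genera $g_1\geq 1$ and $g_2\geq 3$. We write the points of $\HH_g$ as
$$\begin{pmatrix}\tau_1&z\\ z^T&\tau_2\end{pmatrix}.$$
The fiber $t^{-1}(\tau)$ consists of the curves obtained by gluing a point $p\in C_1$ to a point $q\in C_2$, where the marking of each $C_i$ is fixed up to sign. Each connected component $F$ is isomorphic to $C_1\times C_2$, or to $C_2$ if $g_1=1$.

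Fix $F$. Let $\CC_i\to S_i$ be a small Kuranishi family of the marked curve $C_i$, with an origin if $g_i=1$. Put $S=S_1\times S_2$, with base point $0$. Near $F$, the boundary of $\T_g$ is the smooth divisor
$$D=\CC_1\times\CC_2,$$
where $\CC_1$ is replaced by $S_1$ if $g_1=1$. Let $\rho\colon D\to S$ be the projection and $I$ the ideal sheaf of $D$. We have $I/I^2=K_1\otimes K_2$, where $K_1,K_2$ are the cotangent lines at $p,q$ \cite[Chapter XIII]{ACG}.

Let $R_n\subset R$ be the ideal of functions vanishing to order at least $n$ along $D$. An element of $R_n$ has a \textit{leading term} in
$$P_n=\rho_*(I^n/I^{n+1})_0.$$
This is a free $\OO_{S,0}$-module with fiber $H^0(C_1,K^n)\otimes H^0(C_2,K^n)$.

\begin{lemma}\label{lifting}
The map $R_n\to P_n$ is surjective for $n\geq 1$.
\end{lemma}

\begin{proof}
Replace $\T_g$ by a neighborhood of $F$ which is proper over a neighborhood of $\tau$ and has $F$ as its fiber. The line bundle $I$ is ample on $F$, so $(R^1t_*I^n)_\tau=0$ for $n\gg0$. For $n\geq 2$, the K\"unneth formula gives $R^1\rho_*(I^n/I^{n+1})=0$. By descending induction, $(R^1t_*I^n)_\tau=0$ for all $n\geq 2$. Now apply $t_*$ to $0\to I^{n+1}\to I^n\to I^n/I^{n+1}\to 0$.
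\end{proof}

\begin{construction}\label{plumbing}
Near a point of $F$, choose fiber coordinates $x$ on $\CC_1$ and $y$ on $\CC_2$. For $(p,q)\in D$, put $u=x-x(p)$ and $v=y-y(q)$, and replace the node by the neck $uv=s$. Together with coordinates on $D$, the parameter $s$ gives local coordinates on $\T_g$. Its class in $I/I^2$ is $dx\otimes dy$.
\end{construction}

Let $\omega_i=a_i(x)dx$ and $\eta_j=b_j(y)dy$ be the normalized differentials on the fibers of $\CC_1$ and $\CC_2$. We write $a,b$ for the column vectors $(a_i),(b_j)$ and $a',b'$ for their derivatives, evaluated at $p,q$. Let $\tau_1^0,\tau_2^0$ be the period matrices of these fibers. They are functions on $S$.

\subsection{Expansion of the period matrix}

Put $\kappa=-2\pi i$. The following is a special case of the expansions in \cite{Yamada,HN}. We include a proof because we need the shape of the higher terms.

\begin{lemma}\label{expansion}
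In the coordinates of Construction \ref{plumbing}, we have
\begin{align*}
z&=\kappa\Big(s\,ab^T+\frac{s^2}{2}\,a'b'^T\Big)+O(s^3),\\
\tau_2&=\tau_2^0+c_2s^2\,bb^T+c_3s^3\,(bb'^T+b'b^T)+O(s^4)
\end{align*}
for some local functions $c_2,c_3$ on $D$. The analogous formula holds for $\tau_1$.
\end{lemma}

\begin{proof}
Let $\Omega$ be one of the normalized differentials of the plumbed family, and let $\Omega^0$ be its value at $s=0$. On the neck, $\Omega=G(u,v)\,du/u$ with $G$ holomorphic. The core circle of the neck is null-homologous, so
$$\Omega=\sum_{n\geq1}\alpha_n(s)\,u^{n-1}du+\sum_{n\geq1}\beta_n(s)\,v^{n-1}dv$$
with $\alpha_n,\beta_n$ holomorphic. Let $\theta_n$ be the differential on $C_2$ with zero $A$-periods whose only pole is at $q$, with principal part $d(v^{-n})$. Substituting $u=s/v$ and comparing principal parts and $A$-periods, we obtain an identity of power series in $s$:
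\begin{equation}\label{jump}
\Omega|_{C_2}=\Omega^0|_{C_2}+\sum_{n\geq 1}\frac{s^n}{n}\alpha_n(s)\,\theta_n.
\end{equation}
The same holds on $C_1$, with $\beta_n$ in place of $\alpha_n$. By the bilinear relations, the vectors of $B$-periods of $\theta_1$ and $\theta_2$ are $\kappa b$ and $\kappa b'$.

Suppose that $\Omega^0=\omega_i$. Then every $\beta_n$ is $O(s)$, so $\Omega|_{C_1}=\omega_i+O(s^2)$. Thus $\alpha_1=a_i+O(s^2)$ and $\alpha_2=a_i'+O(s^2)$. Taking $B$-periods in (\ref{jump}) gives the formula for $z$.

Suppose that $\Omega^0=\eta_j$. By symmetry, $\beta_1=b_j+O(s^2)$ and $\beta_2=b_j'+O(s^2)$. The identity on $C_1$ then gives $\alpha_n=e_nsb_j+e_n's^2b_j'+O(s^3)$, with $e_n,e_n'$ independent of $j$. By (\ref{jump}), the matrix $\tau_2-\tau_2^0$ is a combination of $s^2bb^T$, $s^3bb'^T$ and $s^3b'b^T$ modulo $s^4$. Symmetrizing gives the formula for $\tau_2$.
\end{proof}

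We call $f\in\OO$ \textit{even} if it is invariant under $z\mapsto -z$.

\begin{lemma}\label{even}
Let $f\in\OO$ be even, and assume that $t^*f\in R_1$. There is a quadratic form $Q$, whose coefficients are holomorphic functions of $(\tau_1^0,\tau_2^0)$, such that
$$t^*f=s^2\,Q(ab^T,ab^T)+s^3\,Q(ab^T,a'b'^T)+O(s^4).$$
Here $Q$ also denotes the associated symmetric bilinear form.
\end{lemma}

\begin{proof}
Write $f=f_0(\tau_1,\tau_2)+f_2(\tau_1,\tau_2;z)+O(z^4)$ with $f_2$ quadratic in $z$. By assumption, $f_0(\tau_1^0,\tau_2^0)$ vanishes identically on $S$. Let $\ell$ be the derivative of $f_0$ with respect to $\tau_2$ at $(\tau_1^0,\tau_2^0)$, viewed as a linear form on symmetric matrices. Differentiating along $S_2$ and using Rauch's formula, we find that $\ell(bb^T)=0$ identically in $y$. Differentiating in $y$ gives $\ell(bb'^T+b'b^T)=0$. Hence $\ell(\tau_2-\tau_2^0)=O(s^4)$ by Lemma \ref{expansion}. The same argument applies to $\tau_1$.

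Since $\tau_i-\tau_i^0=O(s^2)$, Taylor's formula now gives $t^*f_0=O(s^4)$, and so $t^*f=f_2(\tau_1^0,\tau_2^0;z)+O(s^4)$. Inserting the expansion of $z$ proves the lemma with $Q=\kappa^2f_2(\tau_1^0,\tau_2^0;\cdot)$.
\end{proof}

\subsection{Functions which do not come from periods}

Let $H=\{\pm1\}^2\subset\Sp(2g,\Z)$ be the group changing the signs of the markings of $C_1$ and $C_2$ separately. The $H$-invariant elements of $\OO$ are the even ones. The group $H$ contains $\sigma$ and acts transitively on the components of $t^{-1}(\tau)$. If $H_F$ is the stabilizer of $F$, we thus have
$$(t_*\OO_{\T_g})_\tau^H=R^{H_F}.$$
The group $H_F$ is generated by the sign changes of those $C_i$ which are elliptic or hyperelliptic. Such a sign change acts on $D$ and $I/I^2$ through the involution of the family $\CC_i\to S_i$ which extends the elliptic or hyperelliptic involution of $C_i$.

\begin{proposition}\label{obstruction}
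Assume one of the following:
\begin{itemize}
\item[(a)] $g_1\geq 3$, and neither $C_1$ nor $C_2$ is hyperelliptic;
\item[(b)] $g_1\leq 2$, and $C_2$ is hyperelliptic of genus $g_2\geq 4$;
\item[(c)] $g_1=2$, and $C_2$ is non-hyperelliptic with non-surjective Wahl map.
\end{itemize}
Then $\J_g$ is not normal at $\tau$. If moreover $X=J(C_1)\times J(C_2)$ has automorphism group $H$, then $M_g^S$ is not normal at $[X]$.
\end{proposition}

\begin{proof}
It suffices to find an element $r\in R^{H_F}$ which is not of the form $t^*f$ with $f$ even. Indeed, the first claim then follows by taking $H$-invariants in (\ref{criterion}). If $\Aut(X)=H$, the analytic local ring of $M_g^S$ at $[X]$ is the image of $\OO^H$, and its normalization is $R^{H_F}$. This gives the second claim.

By Lemma \ref{lifting} and averaging, every $H_F$-invariant element of $P_n$ with $n\geq1$ is the leading term of an $H_F$-invariant element of $R_n$.

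(a) The group $H_F$ is trivial. Take $r=z_{11}$. It lies in $R_1$ but not in $R_2$, so by Lemma \ref{even} it is not the pullback of an even function.

(b) Let $\iota$ be the involution of $S_2$ induced by the hyperelliptic involution. Its $(-1)$-eigenspace on the cotangent space $H^0(C_2,K^2)$ has dimension $g_2-2\geq 2$. Choose coordinates on $S_2$ diagonalizing $\iota$, and let $w_1,w_2$ be two of the anti-invariant ones. The products $\omega_i\omega_{i'}$ with $i\leq i'$ form a basis of the quadratic differentials in genus $g_1\leq 2$. The Kodaira--Spencer isomorphism therefore gives an equivariant identification
$$P_2=\bigoplus_{i\leq i'}\omega_i\omega_{i'}\otimes\Omega^1_{S/S_1,0}.$$
Take an invariant $r\in R_2$ with leading term $\omega_1^2\otimes(w_1dw_2-w_2dw_1)$.

Suppose that $r=t^*f$ with $f$ even. Compare the coefficients of $\omega_1^2$ in Lemma \ref{even}, and restrict to $\{0\}\times S_2$. By Rauch's formula,
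$$w_1dw_2-w_2dw_1=\sum_{j,k}h_{jk}\,d(\tau_2^0)_{jk},$$
where the $h_{jk}$ are functions of $\tau_2^0$. Hence $2\,dw_1\wedge dw_2=\sum dh_{jk}\wedge d(\tau_2^0)_{jk}$. All functions on the right are $\iota$-invariant, so their differentials at the origin annihilate $\partial/\partial w_1$ and $\partial/\partial w_2$. This is a contradiction.

(c) The group $H_F$ is generated by the hyperelliptic involution of $\CC_1$, which fixes $W(\omega_1\wedge\omega_2)$. Choose $\phi\in H^0(C_2,K^3)$ outside the image of the Wahl map, and extend it over $S_2$. Take an invariant $r\in R_3$ with leading term $W(\omega_1\wedge\omega_2)\otimes\phi$.

Suppose that $r=t^*f$ with $f$ even, and consider the form $Q$ of Lemma \ref{even} at $0\in S$. Write $Q=Q^++Q^-$ according to the decomposition
$$\Sym^2(\C^2\otimes\C^{g_2})=\big(\Sym^2\C^2\otimes\Sym^2\C^{g_2}\big)\oplus\big(\textstyle\bigwedge^2\C^2\otimes\bigwedge^2\C^{g_2}\big).$$
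The form $Q^-$ vanishes on matrices of rank one. Since $r\in R_3$, it follows that $Q^+(ab^T,ab^T)=0$ identically in $x,y$. Applying $\partial_x\partial_y$ gives $4Q^+(ab^T,a'b'^T)=0$. Along $F$, the coefficient of $s^3$ in $r$ is therefore
$$Q^-(ab^T,a'b'^T)=(a_1a_2'-a_2a_1')\sum_{j<k}c_{jk}(b_jb_k'-b_kb_j')$$
for some constants $c_{jk}$. Thus $\phi=\sum c_{jk}W(\eta_j\wedge\eta_k)$, contrary to the choice of $\phi$.
\end{proof}

\subsection{Normal points with two factors}\label{twofactors}

\begin{proposition}\label{normaltwo}
Assume that $g_1=1$ and $C_2$ is not hyperelliptic, or that $g_1=2$ and the Wahl map of $C_2$ is surjective. Then $\J_g$ is normal at $\tau$.
\end{proposition}

\begin{proof}
The fiber $t^{-1}(\tau)$ has two components, which are exchanged by $\sigma$. By (\ref{criterion}), we must show that $t^*\OO=R$. Let $P_n'\subset P_n$ be the set of leading terms of elements of $t^*\OO\cap R_n$. By Lemma \ref{approx}, it suffices to prove that $P_n'=P_n$ for all $n$.

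The map $(\tau_1^0,\tau_2^0)$ is an immersion on $S$. Hence $P_0'=P_0$, and each $P_n'$ is an $\OO_{S,0}$-submodule of $P_n$. By Nakayama's lemma, we only need to check that $P_n'$ spans the fiber $H^0(C_1,K^n)\otimes H^0(C_2,K^n)$.

Put $V=H^0(C_1,K)$. The leading term of $z_{ij}$ is $\kappa\,\omega_i\otimes\eta_j$. By Noether's theorem, the monomials of degree $n$ in $z$ give all of $\Sym^nV\otimes H^0(C_2,K^n)$. This finishes the proof for $g_1=1$. For $g_1=2$, we have
$$H^0(C_1,K^n)=\Sym^nV\ \oplus\ W(\omega_1\wedge\omega_2)\cdot\Sym^{n-3}V,$$
where the second summand is zero for $n<3$. By Lemma \ref{expansion}, the minor $z_{1j}z_{2k}-z_{1k}z_{2j}$ lies in $R_3$ and has leading term
$$\frac{\kappa^2}{2}\,W(\omega_1\wedge\omega_2)\otimes W(\eta_j\wedge\eta_k).$$
The $W(\eta_j\wedge\eta_k)$ span $H^0(C_2,K^3)$. Multiplying the minors by the monomials of degree $n-3$ in $z$, we obtain the remaining summand.
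\end{proof}

\subsection{Normal points with three factors}\label{threefactors}

Let $\tau$ now be the block diagonal period matrix of $E_1\times E_2\times J(C)$, where $E_1,E_2$ are elliptic curves and $C$ is a smooth curve with surjective Wahl map. Let $S$ be the product of small Kuranishi spaces of $E_1,E_2,C$, with base point $0$ and universal curves $\mathcal{E}_1,\mathcal{E}_2,\CC$. Let $D_1,D_2,D_0$ be the boundary divisors of $\T_g$ on which a node splits off the homology of $E_1,E_2,C$, respectively.

A curve in $t^{-1}(\tau)$ is either a chain formed by $E_1,E_2,C$ in some order, or a rational curve with these three curves attached. Fix one of the two signs for the marking of $C$. The corresponding parts of the intersections of the $D_i$ are
\begin{align*}
Y_0&=D_1\cap D_2=\CC\times_S\CC,\\
Y_1&=D_0\cap D_2=\CC\times_S\mathcal{E}_1,\\
Y_2&=D_0\cap D_1=\CC\times_S\mathcal{E}_2.
\end{align*}
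They meet along $Z=D_0\cap D_1\cap D_2=\CC$, which is the diagonal in $Y_0$ and the zero section in $Y_1$ and $Y_2$. The union $F$ of their fibers over $0$ is connected. Thus $t^{-1}(\tau)=F\sqcup\sigma(F)$, and normality is again equivalent to $t^*\OO=R$.

Let $K$ be the relative canonical bundle of $\CC$, and let $K_1,K_2$ be its two pullbacks to $Y_0$. We trivialize the cotangent bundles of the elliptic curves by their normalized differentials. On the space of two-pointed curves, the cotangent line at either point is the canonical bundle twisted by the diagonal. The conormal bundles of the $D_i$ therefore restrict as follows:
\begin{equation}\label{conormal}
\begin{aligned}
\OO(-D_1)|_{Y_0}&=K_1(Z),&\qquad \OO(-D_2)|_{Y_0}&=K_2(Z),\\
\OO(-D_0)|_{Y_1}&=K(Z),&\qquad \OO(-D_2)|_{Y_1}&=\OO_{Y_1}(Z).
\end{aligned}
\end{equation}
The formulas for $Y_2$ are symmetric to those for $Y_1$.

Fix a point $y\in Z\cap F$. Choose coordinates at $y$ consisting of equations $s_i$ for the $D_i$ and coordinates along $Z$. For $r\in R$, write
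$$r=\sum_{a,b,c\geq0}r_{abc}\,s_1^as_2^bs_0^c,\qquad \Sigma(r)=\{(a,b,c)\mid r_{abc}\not\equiv 0\}.$$
Tuples of exponents are ordered componentwise.

We will use the following observation. Suppose that $s_2^bs_0^c$ occurs in $r$, but no monomial in $s_2,s_0$ properly dividing it does. Then its coefficient extends to a section of $\OO(-bD_2-cD_0)$ on all of $Y_1$. Indeed, the quotient of $\OO_{\T_g}$ by the globally defined ideal $(s_2^{b+1},s_0^{c+1})$ is filtered by line bundles on the connected manifold $Y_1$, one for each monomial dividing $s_2^bs_0^c$. By the identity theorem, the lower coefficients of $r$ successively vanish on all of $Y_1$. The same applies to $Y_0$ and $Y_2$.

\begin{lemma}\label{gap}
If $(a,b,c)$ is a minimal element of $\Sigma(r)$, then $b+c-a$ and $a+c-b$ belong to $\{0,2,3,4,\dots\}$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat $b+c-a$. Among the pairs of last two entries of elements of $\Sigma(r)$, choose a minimal one $(b',c')\leq(b,c)$. Let $a'$ be the least integer with $(a',b',c')\in\Sigma(r)$. By (\ref{conormal}), the coefficient of $s_2^{b'}s_0^{c'}$ is a section of $K^{c'}((b'+c')Z)$ on $Y_1$. It vanishes to order exactly $a'$ along $Z$.

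On a general fiber of $Y_1\to\CC$, this section is a nonzero elliptic function. It is holomorphic away from the origin, where its order is $a'-b'-c'$. A nonzero elliptic function without poles is constant, and no elliptic function has a single simple pole. Hence $b'+c'-a'\in\{0,2,3,\dots\}$.

If $(b',c')=(b,c)$, then $a'=a$ and we are done. Otherwise, the minimality of $(a,b,c)$ gives $a<a'\leq b'+c'<b+c$, so that $b+c-a\geq 2$.
\end{proof}

Let $z_{ij}$, for $i=1,2$, be the entries of the period matrix linking $E_i$ to $C$, and let $w$ be the entry linking $E_1$ to $E_2$. The function $z_{ij}$ vanishes on $D_i$. On $Y_0$, its coefficient of $s_i$ is
\begin{equation}\label{zlead}
\kappa\,\eta_j(p_i)\in H^0(Y_0,K_i)\subset H^0(Y_0,K_i(Z)),
\end{equation}
where the $\eta_j$ are the normalized differentials of $\CC$ and $(p_1,p_2)\in Y_0$. For $p_1\neq p_2$, this is Lemma \ref{expansion} applied to the curve $E_i\cup C$, and it extends to $Z$ by continuity.

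The function $w$ vanishes on $D_1$ and $D_2$. We apply the following result of Drakengren \cite[Lemma 2.8]{Dra}: if two components of positive genus of a compact type curve are joined by a chain of rational components, then the block of the period matrix linking them is divisible by the product of the smoothing parameters along the chain, and some entry of the quotient is a unit. In our situation, it gives
\begin{equation}\label{wlead}
w=s_1s_2\cdot\text{unit}
\end{equation}
near every point of $Z\cap F$. The coefficient of $s_1s_2$ in $w$ is thus a meromorphic section of $K_1\otimes K_2$ on $Y_0$ with a double pole along $Z$. Its leading polar coefficient is a nowhere vanishing function on $Z$, hence a unit of $\OO_{S,0}$.

\begin{proposition}\label{normalthree}
The locus $\J_g$ is normal at $E_1\times E_2\times J(C)$.
\end{proposition}

\begin{proof}
Let $\mathcal{I}=(s_1,s_2)$ be the ideal of $Y_0$, and let $r\in R$ be a section of $\mathcal{I}^n$. We show that $r$ is congruent modulo $\mathcal{I}^{n+1}$ to an element of $t^*\OO$. The proposition then follows from Lemma \ref{approx}.

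By (\ref{conormal}), the class of $r$ in $\mathcal{I}^n/\mathcal{I}^{n+1}$ has components
$$r_{ab}\in H^0\big(Y_0,K_1^a\otimes K_2^b(nZ)\big),\qquad a+b=n.$$
Fix $(a,b)$. We remove $r_{ab}$ by subtracting elements of $t^*\OO$ divisible by $s_1^as_2^b$, which does not affect the other components. The period map is an immersion on $S$, so we may take linear combinations with coefficients in $\OO_{S,0}$. A monomial in the $z_{ij}$ has \textit{bidegree} $(d_1,d_2)$ if it has degree $d_i$ in the $i$-th row.

Regard $r_{ab}$ as a meromorphic section of $K_1^a\otimes K_2^b$, and suppose that it has a pole of order $m>0$ along $Z$. Put $c=n-m$. The leading polar coefficient of $r_{ab}$ is a section of $K^c$ on $Z=\CC$. The triple $(a,b,c)$ is minimal in $\Sigma(r)$, so Lemma \ref{gap} gives
$$2a-m,\ 2b-m\in\{0,2,3,\dots\}.$$
There are two cases.
\begin{itemize}
\item If $m=2e$, then $a,b\geq e$. Consider the functions $w^e\mu$, where $\mu$ is a monomial of bidegree $(a-e,b-e)$. By (\ref{zlead}) and (\ref{wlead}), their $(a,b)$-components have poles of order at most $m$. Up to units, the coefficients of order $m$ are the monomials of degree $c$ in the $\eta_j$.
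\item If $m=2e-1$, then $a,b\geq e+1$. Consider the functions $w^e(z_{1j}z_{2k}-z_{1k}z_{2j})\mu$, where $\mu$ has bidegree $(a-e-1,b-e-1)$. The section $\eta_j(p_1)\eta_k(p_2)-\eta_k(p_1)\eta_j(p_2)$ vanishes on the diagonal, with first-order term $\pm W(\eta_j\wedge\eta_k)$. Hence the $(a,b)$-components again have poles of order at most $m$. Up to units, the coefficients of order $m$ are the products of the $W(\eta_j\wedge\eta_k)$ with the monomials of degree $c-3$ in the differentials.
\end{itemize}
In both cases, these coefficients span $H^0(C,K^c)$, by Noether's theorem and the surjectivity of $W$. They therefore generate the $\OO_{S,0}$-module of sections of $K^c$, and we can lower the pole order of $r_{ab}$ by a subtraction.

After finitely many steps, $r_{ab}$ is a holomorphic section of $K_1^a\otimes K_2^b$. By the K\"unneth formula, Noether's theorem and (\ref{zlead}), it is then the component of a combination of monomials of bidegree $(a,b)$.
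\end{proof}

\subsection{Proof of Theorem \ref{refinedthm}}\label{proofrefined}

\begin{proof}[Proof of Theorem \ref{refinedthm}]
The points in (1) and (2) are normal by Propositions \ref{normaltwo} and \ref{normalthree}. For the converse, we use that the non-normal locus is closed, and that every product of Jacobians is a limit of Jacobians of general smooth curves.

If $X$ is a product of two factors of dimension at least $3$, then $\tau$ is not normal by Proposition \ref{obstruction}(a). If $g\leq 6$ and $X$ has a factor of dimension $2$, then $\tau$ is not normal by Proposition \ref{obstruction}(c), since the Wahl map is never surjective in genus $3$ or $4$.

Assume that neither case applies. If all indecomposable factors of $X$ had dimension at most $2$, then $X$ would have a factor of dimension $2$ and a factor of dimension $3$ or $4$. The first is excluded for $g\leq 6$, and the second for $g\geq 7$. Hence $X=B\times J(C)$ with $C$ smooth of genus at least $3$. Our assumption then forces $\dim B\leq 2$ and $g(C)\geq 4$.

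If $C$ is hyperelliptic, then $\tau$ is not normal by Proposition \ref{obstruction}(b). If $\dim B=2$ and $C$ is non-hyperelliptic with non-surjective Wahl map, then $\tau$ is not normal by Proposition \ref{obstruction}(c). In both cases, a decomposable $B$ is obtained as a limit. Only the points in (1) and (2) remain.
\end{proof}

\begin{remark}\label{coarse}
The space $M_g^S\cap A_g$ is locally a finite quotient of $\J_g$, so it is normal wherever $\J_g$ is. Conversely, the limits in the proof can be taken through points with automorphism group $H$, except possibly when $X=B\times J(C)$ with $\dim B=2$ and $C$ is non-hyperelliptic with nontrivial automorphisms. Outside this case, $M_g^S$ is normal at $[X]$ if and only if $\J_g$ is normal at $\tau$.
\end{remark}

\section{The Satake compactification}

\subsection{The cusps in genus 4}

To extend modular forms from the Schottky divisor, we need a vanishing result on $A_4$. Let $A$ be the moduli space of principally polarized abelian fourfolds with symplectic level $3$ structure, and put $G=\Sp(8,\Z/3)$. Cohomology on $A$ is algebraic. The use of torsion-freeness in the proof below follows the treatment of log canonical singularities in \cite{AH}.

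\begin{proposition}\label{vanishing}
We have $H^1(A,\lambda^k)^G=0$ for all sufficiently large even $k$.
\end{proposition}

\begin{proof}
Let $\overline A$ be the Satake compactification of $A$, on which $\lambda$ is an ample line bundle, and let $q\colon \overline A\to A_4^S$ be the quotient by $G$. Choose a $G$-equivariant smooth projective toroidal compactification $\pi\colon Y\to\overline A$ with simple normal crossings boundary $\Delta$ \cite{AMRT}. We have $K_Y+\Delta=5\pi^*\lambda$ \cite{Mumford}, and every closed stratum of $\Delta$ maps onto some $A_h^S$ with $h\leq 3$. After a barycentric subdivision, the preimage in $Y$ of each such $A_h^S$ is a union of components of $\Delta$.

The higher Koecher principle \cite{Lan} states that $H^i(Y,\pi^*\lambda^k)\to H^i(A,\lambda^k)$ is bijective for $i<c-1$, where $c=4$ is the codimension of $\overline A\setminus A$. Together with Serre vanishing on $\overline A$, it gives
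$$H^1(A,\lambda^k)^G=H^0(A_4^S,\mathcal{F}),\qquad \mathcal{F}=\big(q_*(R^1\pi_*\OO_Y\otimes\lambda^k)\big)^G$$
for $k\gg0$. We show that $\mathcal{F}=0$ for even $k$.

Let $\Delta'$ be a union of components of $\Delta$, possibly empty. Then $-\Delta'$ differs from $K_Y+(\Delta-\Delta')$ by a pullback from $\overline A$. By the torsion-freeness theorem of Ambro and Fujino \cite[Theorem 3.16.3]{Fujino}, every associated point of $R^1\pi_*\OO_Y(-\Delta')$ is the generic point of the image of $Y$ or of a stratum of $\Delta-\Delta'$.

Suppose that $\mathcal{F}\neq0$. Taking $\Delta'=0$ shows that the support of $\mathcal{F}$ is $A_h^S$ for some $h\leq 3$. Now let $\Delta'$ be the reduced preimage of this $A_h^S$. No stratum of $\Delta-\Delta'$ lies in $\Delta'$. Hence $R^1\pi_*\OO_Y(-\Delta')$ has no nonzero local section supported on $\pi(\Delta')$. From the exact sequence
$$\pi_*\OO_{\Delta'}\to R^1\pi_*\OO_Y(-\Delta')\to R^1\pi_*\OO_Y\to R^1\pi_*\OO_{\Delta'},$$
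whose first map must be zero, we obtain an injection
$$\mathcal{F}\hookrightarrow\big(q_*(R^1\pi_*\OO_{\Delta'}\otimes\lambda^k)\big)^G.$$

Let $x\in\overline A$ lie over a general point of $A_h$. Its stabilizer $G_x$ acts on the fiber of $\lambda$ by signs. The fiber $Y_x$ of $\Delta'\to\pi(\Delta')$ is a projective simple normal crossings variety, so $H^1(Y_x,\C)$ surjects onto $H^1(Y_x,\OO_{Y_x})$. By generic base change, we reach a contradiction once we show that $H^1(Y_x,\C)^{G_x}=0$.

Let $\Gamma_x\subset\Sp(8,\Z)$ be the stabilizer of a lift $\tilde x\in\HH_h$ of $x$ to the standard boundary component. The point $q(x)$ has a basis of neighborhoods whose intersections with $A_4$ are the quotients $\Gamma_x\backslash U$, with
$$U=\big\{\tau\in\HH_4\ \big|\ \tau_1\in U_1,\ \ v^T\,\mathrm{Im}(\tau)\,v>N\text{ for all }v\in\mathbb{R}^h\times(\Z^{4-h}\setminus 0)\big\}.$$
Here $\tau_1$ is the upper left $h\times h$ block, $U_1$ is a small convex neighborhood of $\tilde x$, and $N$ is large \cite[Kapitel II]{Freitag}. The sets $U$ are convex. Restriction to the complement of a divisor in a manifold is injective on $H^1(-,\C)$. Passing to the limit over neighborhoods of $Y_x$, we thus obtain an injection
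$$H^1(Y_x,\C)^{G_x}\hookrightarrow H^1(\Gamma_x\backslash U,\C)=\Hom(\Gamma_x,\C).$$

As $x$ is general, $\Gamma_x$ is generated by $-1$, by $\GL(4-h,\Z)$ and by the integral unipotent radical. The latter is a central extension of $\Z^{2h}\otimes\Z^{4-h}$ by the lattice of symmetric matrices of size $4-h$. A homomorphism $\Gamma_x\to\C$ vanishes on $\GL(4-h,\Z)$, which has finite abelianization. It also vanishes on the symmetric matrices: for $h\geq1$ commutators generate a subgroup of finite index in them, and for $h=0$ they admit no nonzero $\GL(4,\Z)$-invariant linear form. Finally, it vanishes on $\Z^{2h}\otimes\Z^{4-h}$, on which $-1\in\GL(4-h,\Z)$ acts by $-1$. Hence $\Hom(\Gamma_x,\C)=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{mainthm} and \ref{formsthm}}\label{final}

Let $g\geq 3$, let $\nu\colon\widetilde M\to M_g^S$ be the normalization, and put $\mathcal{Q}=\nu_*\OO_{\widetilde M}/\OO_{M_g^S}$. The support of $\mathcal{Q}$ is the non-normal locus. The space $M_g$ is an open subset of $\widetilde M$ whose complement has codimension $2$. For multiples $k$ of $k_0$, we thus have $H^0(\mathcal{M}_g,\lambda^k)=H^0(\widetilde M,\lambda^k)$. If $k$ is also large, Serre vanishing gives
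\begin{equation}\label{coker}
\operatorname{coker}(\mathrm{res}_k)=H^0(M_g^S,\mathcal{Q}\otimes\lambda^k).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $g\leq 3$, the variety $M_g^S=A_g^S$ is normal.

Let $g=4$. By \cite{Igusa}, the Schottky form, which has weight $8$, generates the ideal of $\J_4$. This hypersurface is smooth outside the hyperelliptic and decomposable loci, which have codimension at least $2$ in it. By Serre's criterion, $\J_4$ is normal, and so is $M_4^S\cap A_4$. A section of $\lambda^k$ on $\widetilde M$ therefore defines a $G$-invariant section on the Jacobian locus $J\subset A$. Consider the $G$-equivariant sequence
$$0\to\lambda^{k-8}\to\lambda^k\to\lambda^k|_J\to0.$$
For large multiples $k$ of $k_0$, Proposition \ref{vanishing} shows that the section lifts to $H^0(A,\lambda^k)^G=M_k(\Sp(8,\Z))$. Thus $\mathrm{res}_k$ is surjective, and $\mathcal{Q}=0$ by (\ref{coker}).

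Let $g\geq 5$. Apply Proposition \ref{obstruction} to general curves, using case (c) with $(g_1,g_2)=(2,3)$ if $g=5$, and case (a) with $(g_1,g_2)=(3,g-3)$ if $g\geq6$. This gives a family of non-normal points of $M_g^S$ of dimension $3g-6$.

Conversely, by Theorem \ref{refinedthm} and Remark \ref{coarse}, every non-normal point lies in one of three loci. These are the cusps, the products of two factors of dimension at least $2$, and the products of an elliptic curve with a hyperelliptic Jacobian. Their dimensions are $3g-6$, $3g-6$ and $2g-2$. The non-normal locus therefore has dimension exactly $3g-6$. In particular, $M_g^S$ is regular in codimension $1$ but not normal, so it is not Cohen--Macaulay by Serre's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formsthm}]
By (\ref{coker}), the dimension of the cokernel is given by the Hilbert polynomial of $\mathcal{Q}$. By Theorem \ref{mainthm}, this polynomial is zero for $g=3,4$ and has degree $3g-6$ for $g\geq5$.
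\end{proof}

\end{document}
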